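\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\be}{\begin{equation}\label}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title[Liouville theorems in Lipschitz domains]{Liouville type theorems and a priori bounds\\ in Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for $1<p\le \frac{n+2}{n-2}$, the equation $-\Delta u=u^p$ has no positive solution vanishing on the boundary of a Lipschitz epigraph. The same holds for entire solutions of $u_t-\Delta u=u^p$ when $p$ is subcritical. There is no assumption on the growth of $u$ or on the size of the Lipschitz constant. Consequently, the a priori estimate of Gidas and Spruck and the universal parabolic estimate of Pol\'a\v cik, Quittner and Souplet hold in every bounded Lipschitz domain, in the whole subcritical range. Both can fail in a bi-Lipschitz image of a cube. We also treat the Lane-Emden system, and we extend to Lipschitz epigraphs the classification theorem of Porretta and Souplet for $-\Delta u=|\nabla u|^p$.
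\end{abstract}

\maketitle

\section{Introduction and main results}

This paper deals with superlinear Dirichlet problems in a \emph{Lipschitz epigraph}
\be{epi}
\Omega=\{x=(x',x_n)\in\R^n;\ x_n>g(x')\},
\ee
where $n\ge2$ and $g:\R^{n-1}\to\R$ is globally Lipschitz continuous. For $p>1$, we consider the Emden equation, its parabolic counterpart and the elliptic Hamilton-Jacobi equation:
\begin{alignat}{3}
-\Delta u&=u^p,\quad u\ge 0&\quad&\hbox{in }\Omega,&\qquad u&=0\ \hbox{ on }\partial\Omega,\label{LE}\\
u_t-\Delta u&=u^p,\quad u\ge 0&&\hbox{in }\Omega\times\R,& u&=0\ \hbox{ on }\partial\Omega\times\R,\label{NH}\\
-\Delta u&=|\nabla u|^p&&\hbox{in }\Omega,& u&=0\ \hbox{ on }\partial\Omega.\label{HJ}
\end{alignat}
Solutions are always classical inside the domain and continuous up to its boundary. We write $p_S=(n+2)/(n-2)$ if $n\ge3$, and $p_S=\infty$ if $n=2$.

A main use of Liouville type theorems is to prove a priori estimates by rescaling. Near the boundary of a $C^1$ domain, rescaling leads to the half-space $\R^n_+$. Near the boundary of a Lipschitz domain it leads to a set of the form \eqref{epi}, which need not be a cone and need not lie in any half-space. The method of moving planes then has no starting position. We first describe the state of the subject, beginning with \eqref{LE}.

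\begin{itemize}
\item[$\bullet$] Gidas and Spruck proved that there is no positive solution in $\R^n$ for $p<p_S$ \cite{GS1}, and none in $\R^n_+$ for $p\le p_S$ \cite{GS2}. They deduced their a priori estimate for subcritical problems in bounded $C^1$ domains \cite{GS2}; see also \cite{FLN}. For $p>p_S$, nonexistence in $\R^n_+$ is known for solutions which are bounded \cite{CLZ}, monotone \cite{DSS}, or stable outside a compact set \cite{DFP}.

\item[$\bullet$] Esteban and Lions \cite{EL} ruled out solutions of finite energy in smooth epigraphs. Moving planes can be used when $g$ is coercive \cite{EL} and, under suitable assumptions, when $g$ is bounded from below \cite{BFS}. The sliding method of \cite{BCN} applies to all Lipschitz epigraphs, but requires nonlinearities of Allen-Cahn type.

\item[$\bullet$] Cones are studied in \cite{DQ,DFP}. Dai and Qin \cite{DQ} obtain a priori estimates in nonsmooth domains whose rescaled limits are cones.

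\item[$\bullet$] In general bounded Lipschitz domains, McKenna and Reichel \cite{MR} proved a priori estimates, even for very weak solutions, below an exponent which depends on the domain and does not exceed $(n+1)/(n-1)$.
\end{itemize}

\noindent For the parabolic problem \eqref{NH}:

\begin{itemize}
\item[$\bullet$] Quittner \cite{Q} showed that there is no positive solution in $\R^n\times\R$ for $p<p_S$. By the work of Pol\'a\v cik, Quittner and Souplet \cite{PQS2}, this gives universal bounds, and in particular the blow-up rate, in domains of class $C^2$.
\end{itemize}

\noindent For the Hamilton-Jacobi problem \eqref{HJ}:

\begin{itemize}
\item[$\bullet$] In $\R^n_+$ all solutions are functions of $x_n$. This is due to Filippucci, Pucci and Souplet \cite{FPS} for $p>2$. For $1<p\le2$ it is due to Porretta and Souplet \cite{PS}, who removed a boundedness assumption made in \cite{PV}.
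\end{itemize}

To our knowledge, the following question has remained open:
\be{OQ}
\hbox{Does the Gidas-Spruck estimate hold in all Lipschitz domains, for all $p<p_S$?}
\ee

\begin{rem}
Further half-space theorems have appeared very recently, for general nonlinearities \cite{A1,A2} and for the Lane-Emden system \cite{CHZ,LS}. They concern flat boundaries.
\end{rem}

We answer \eqref{OQ} affirmatively, in the elliptic and in the parabolic case. Our main result is the following.

\begin{thm}\label{thm1}
Let $\Omega$ be a Lipschitz epigraph.

\emph{(i)} If $1<p<p_S$, then the only solution of \eqref{NH}, and hence of \eqref{LE}, is $u\equiv0$.

\emph{(ii)} If $n\ge3$ and $p=p_S$, then the only solution of \eqref{LE} is $u\equiv0$.
\end{thm}

No boundedness, monotonicity, stability or energy condition is imposed on $u$. In the next statement, a Lipschitz domain is one which, near each boundary point, coincides with a Lipschitz epigraph in suitable orthonormal coordinates.

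\begin{thm}\label{thm2}
Let $D\subset\R^n$ be a bounded Lipschitz domain and $1<p<p_S$. Let $\mathcal L=\sum a_{ij}\partial_{ij}+\sum b_i\partial_i$ be uniformly elliptic, with coefficients in $C(\overline D)$. Let $f\in C(\overline D\times[0,\infty))$ satisfy
$$\lim_{s\to\infty}s^{-p}f(x,s)=m(x)>0,\quad\hbox{uniformly for }x\in\overline D.$$
There exists $C>0$ such that, for all $T>0$, any nonnegative solution of $u_t-\mathcal Lu=f(x,u)$ in $D\times(0,T)$ with $u=0$ on $\partial D\times(0,T)$ satisfies
\be{univ}
\|u(\cdot,t)\|_\infty\le C\bigl(1+t^{-1/(p-1)}+(T-t)^{-1/(p-1)}\bigr),\quad 0<t<T.
\ee
In particular, the nonnegative solutions of $-\mathcal Lu=f(x,u)$ in $D$ with $u=0$ on $\partial D$ form a bounded subset of $L^\infty(D)$.
\end{thm}

Boundary H\"older and boundary Harnack estimates survive bi-Lipschitz deformations of the domain. Theorem~\ref{thm2} does not.

\begin{prop}\label{prop1}
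Let $n\ge3$ and $n/(n-2)<p<p_S$. There is a bi-Lipschitz homeomorphism $\Phi$ of $\R^n$ such that, in $D=\Phi((0,1)^n)$, the positive solutions of $-\Delta u=u^p$ with $u=0$ on $\partial D$ form an unbounded subset of $L^\infty(D)$.
\end{prop}

Our method also applies to the Lane-Emden system
\be{sys}
-\Delta u=v^p,\qquad -\Delta v=u^q,\qquad u,v\ge0.
\ee

\begin{thm}\label{thm3}
Let $p,q>1$ with $\frac1{p+1}+\frac1{q+1}>1-\frac2n$, and assume that \eqref{sys} has no positive solution in $\R^n$. Then, with zero boundary conditions, \eqref{sys} has only the trivial solution in any Lipschitz epigraph, and its solutions in any bounded Lipschitz domain are a priori bounded in $L^\infty$.
\end{thm}

The assumption in $\R^n$ is the Lane-Emden conjecture. It holds for $n\le4$ (see \cite{So} and its references), and a proof for all $n$ has been announced in \cite{OA}.

We finally turn to \eqref{HJ}. Let $d(x)={\rm dist}(x,\partial\Omega)$ and $\beta=1/(p-1)$. For $p>2$, let $U_0(s)=\beta^\beta s^{1-\beta}/(1-\beta)$, so that $U_0(x_n)$ solves \eqref{HJ} in $\R^n_+$.

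\begin{thm}\label{thm4}
\emph{(i)} Let $1<p<2$ and let $\Omega$ be a Lipschitz epigraph. For each $\ell\ge0$, problem \eqref{HJ} has exactly one solution $u_\ell$ such that $u_\ell(x)\to\ell$ as $d(x)\to\infty$, and there are no other solutions. Moreover $0\le u_\ell\le\ell$, and $u_\ell<u_{\ell'}$ in $\Omega$ if $\ell<\ell'$.

\emph{(ii)} Let $p=2$ and let $\Omega$ be a Lipschitz epigraph. The solutions of \eqref{HJ} are the functions $\log(1+cH)$ with $c\ge0$, where $H$ is a fixed positive harmonic function in $\Omega$ vanishing on $\partial\Omega$.

\emph{(iii)} Let $p>2$ and let $\Omega\ne\R^n$ be any open set. Then no solution of \eqref{HJ} changes sign, and every solution satisfies $u\le U_0(d)$. If $\Omega$ is convex and is not a half-space, then $u\equiv0$.
\end{thm}

When $g=0$, uniqueness and translation invariance in (i) and (ii) give back the theorem of \cite{PS}. We do not address \eqref{LE} for $p>p_S$, and for $p>2$ we do not classify the solutions of \eqref{HJ} in nonconvex domains.

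The proof of Theorem~\ref{thm1} starts from the Rellich identity for vertical translations. This identity is the tool of \cite{EL}, and is classical in linear theory on Lipschitz domains \cite{JK}. Dancer and Weth \cite{DW} combined variational identities with Harnack and doubling arguments to treat elliptic systems in a half-space. Here the energy may be infinite and the boundary is rough. The main point is to pair two inequalities. The Rellich identity bounds the squared $L^2$ norm of the boundary flux by $1/R$ times the energy at scale $R$ (Lemma~\ref{lemRellich}). Conversely, since $u$ is a nonnegative supersolution, the energy in a boundary layer of width $\delta$ is at most a multiple of $\delta$ times that squared norm (Lemma~\ref{lemFlux}). Thus a layer of width $\delta\ll R$ carries only a small fraction of the energy, and the rest is controlled by known interior estimates. When $p=p_S$ the solution may concentrate, and we use cut-off functions which are constant near the concentration points (Lemma~\ref{lemCut}). The proof of Theorem~\ref{thm4}(i) relies on the rescaling argument of \cite{PS}.

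\section{Proof of Theorem~\ref{thm1}}

Let $L\ge1$ be a Lipschitz constant for $g$ and let $e_n=(0,\dots,0,1)$. We set
$$h(x)=x_n-g(x'),\qquad S_s=\{0<h<s\},\qquad \kappa=\frac1{8L},\qquad \alpha=\frac2{p-1}.$$
The function $h$ is $2L$-Lipschitz on $\R^n$, and $d\le h\le 2Ld$ in $\Omega$. Solutions are extended by $0$ outside $\Omega$. We write $B_R=B(0,R)$ and $Q_R=B_R\times(-R^2,R^2)$. In this section $C,c$ are positive constants depending only on $n,p,L$.

Let $u$ be a solution of \eqref{NH}. Solutions of \eqref{LE} are regarded as time independent solutions of \eqref{NH}. We put
$$\E=|\nabla u|^2+u^{p+1},\qquad E(R)=\iint_{Q_R}\E,\qquad
J(R)=\limsup_{s\to0^+}\frac1s\iint_{Q_R\cap(S_s\times\R)}|\nabla u|^2 .$$
The quantity $J$ plays the role of the squared $L^2$ norm of the normal derivative. Let $X$ be the space of functions in $L^2(\R;H^1_0(\Omega))$ with bounded support.

The first three lemmas hold for every $p>1$. We begin with a local energy estimate.

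\begin{lemma}\label{lemEnergy}
We have $u\in H^1_{loc}(\R^{n+1})$, $\zeta u\in X$ for all $\zeta\in C_c^\infty(\R^{n+1})$, and
\be{weak}
\iint\nabla u\cdot\nabla\phi=\iint(u^p-u_t)\phi\quad\hbox{for all }\phi\in X.
\ee
Moreover,
\be{ut}
\iint_{Q_a}u_t^2\le C(b-a)^{-2}E(b),\quad 0<a<b.
\ee
\end{lemma}

\begin{proof}
Let $\zeta\in C_c^\infty(\R^{n+1})$ and $w_\eps=(u-\eps)_+$. Then $\zeta^2w_\eps$ has compact support in $\Omega\times\R$, and multiplying the equation by it gives
$$\iint\zeta^2|\nabla w_\eps|^2=\iint\bigl(\zeta^2u^pw_\eps+\zeta\zeta_tw_\eps^2-2\zeta w_\eps\nabla w_\eps\cdot\nabla\zeta\bigr).$$
Since $u$ is locally bounded, $\zeta w_\eps$ stays bounded in $L^2(\R;H^1_0(\Omega))$ as $\eps\to0$. Hence $w:=\zeta u\in X$, and therefore $F:=w_t-\Delta w\in L^2(\Omega\times\R)$. The Fourier transform in $t$ satisfies $i\tau\hat w-\Delta\hat w=\hat F$. Multiplying by the conjugate of $\hat w$ and taking imaginary parts, we get $|\tau|\|\hat w\|_2\le\|\hat F\|_2$. Thus $w_t\in L^2$, and \eqref{weak} follows by density.

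Now let $\tilde u(x,t)=u(x,t-s)$ with $s>0$, and take $\phi=\zeta^2(u-\tilde u)/s$ in \eqref{weak}. We use $2\nabla u\cdot\nabla(u-\tilde u)\ge|\nabla u|^2-|\nabla\tilde u|^2$, shift the time variable in the last term, and let $s\to0$. This yields
$$\iint\zeta^2u_t^2\le\iint\zeta\zeta_t\Bigl(|\nabla u|^2-\frac{2u^{p+1}}{p+1}\Bigr)-2\iint\zeta u_t\nabla u\cdot\nabla\zeta .$$
Choose $0\le\zeta\le1$ supported in $Q_b$, with $\zeta=1$ in $Q_a$ and $|\zeta_t|+|\nabla\zeta|^2\le C(b-a)^{-2}$. Then Young's inequality gives \eqref{ut}.
\end{proof}

Next comes the Rellich inequality. To avoid traces of $\nabla u$ on $\partial\Omega$, we derive it with difference quotients, in the spirit of \cite{Sa}.

\begin{lemma}\label{lemRellich}
Let $\zeta=\zeta(x)\ge0$ be a Lipschitz function on $\Omega$ with bounded support, and let $I$ be a bounded interval. Then
$$\limsup_{s\to0^+}\frac1s\int_I\int_{S_s}\zeta|\nabla u|^2\le\int_I\int_\Omega\bigl(3|\nabla\zeta|\,\E+2\zeta|u_t||\nabla u|\bigr).$$
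In particular, $J(R)<\infty$ for all $R>0$.
\end{lemma}

\begin{proof}
Let $u^s(x,t)=u(x-se_n,t)$. Since $\Omega+se_n\subset\Omega$, the function $\phi=2\zeta(u-u^s)\mathbf 1_I(t)/s$ belongs to $X$. We insert it in \eqref{weak} and use
$$2\nabla u\cdot\nabla(u-u^s)=|\nabla(u-u^s)|^2+|\nabla u|^2-|\nabla u^s|^2 .$$
With $G=u^p-u_t$, and all integrals taken over $\Omega\times I$, we obtain
$$\frac1s\iint\zeta|\nabla(u-u^s)|^2=\iint|\nabla u|^2\,\frac{\zeta(x+se_n)-\zeta(x)}s+2\iint\frac{u-u^s}s\,\bigl(G\zeta-\nabla u\cdot\nabla\zeta\bigr).$$
As $s\to0$ we have $(u-u^s)/s\to\partial_nu$ in $L^2_{loc}(\R^{n+1})$. Also $u^s=0$ in $S_s$. Hence
\be{rell}
\limsup_{s\to0^+}\frac1s\int_I\int_{S_s}\zeta|\nabla u|^2\le\iint\Bigl(|\nabla u|^2\partial_n\zeta+2\,\partial_nu\,\bigl(G\zeta-\nabla u\cdot\nabla\zeta\bigr)\Bigr).
\ee
It remains to note that $\iint\zeta u^p\partial_nu=-\frac1{p+1}\iint u^{p+1}\partial_n\zeta$.
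\end{proof}

The key step is a converse inequality, in which the flux controls the solution at every height. For $x\in\Omega$, let $M(x,t)$ be the mean value of $u$ over
$$B(x,\kappa r)\times(t-r^2,t),\quad\hbox{where } r=h(x).$$

\begin{lemma}\label{lemFlux}
For all $a,\delta>0$,
$$\iint_{Q_a\cap(S_\delta\times\R)}\frac{M^2}{h^2}\le C\delta\,J(a+2\delta).$$
\end{lemma}

\begin{proof}
We claim that, for $x\in\Omega$, $r=h(x)$ and $0<s<r/2$,
\be{point}
\frac{M^2(x,t)}{r^2}\le\frac C{r^{n+1}s}\int_{t-r^2}^{t+r^2}\int_{\Sigma}|\nabla u|^2,\qquad\Sigma:=\{y\in S_s;\ |y'-x'|<2\kappa r\}.
\ee
From the equation we shall only use that $u_t-\Delta u\ge0$. By parabolic scaling we may therefore assume $r=1$.

We use a test function whose support travels from $x$ to the exterior of $\Omega$. For $0\le\tau\le1$, let
$$z=y-x+2\tau e_n,\qquad\chi=(4\kappa^2-|z|^2)_+,\qquad\xi(y,\tau)=e^{\Lambda\tau}\chi^3 .$$
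A direct computation gives
$$e^{-\Lambda\tau}(\xi_\tau+\Delta\xi)=\chi\bigl[\Lambda\chi^2-(12z_n+6n+24)\chi+96\kappa^2\bigr],$$
which is nonnegative for $\Lambda=\Lambda(n,L)$ large. Let $\theta=\min(h_+/s,1)$. We have $h\ge\frac12$, hence $\theta=1$, on the support of $\xi(\cdot,0)$. We have $h\le-\frac12$, hence $\theta=0$, on the support of $\xi(\cdot,1)$.

Fix $t_0\in(t-1,t)$. In \eqref{weak}, take $\phi(y,t_0+\tau)=\theta(y)\xi(y,\tau)$ for $0<\tau<1$, and $\phi=0$ at other times. Dropping $u^p\phi\ge0$ and integrating by parts, we get
$$\int u(y,t_0)\xi(y,0)\,dy+\iint u\,\theta\,(\xi_\tau+\Delta\xi)\le\iint(\xi\nabla u-u\nabla\xi)\cdot\nabla\theta .$$
Now $|\nabla\theta|\le2Ls^{-1}\mathbf 1_{S_s}$ a.e. Since $u$ vanishes on $\partial\Omega$, integration along vertical segments gives $\int_\Sigma u\le s\int_\Sigma|\nabla u|$. Also $\xi(\cdot,0)\ge c$ in $B(x,\kappa)$. Consequently,
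$$\int_{B(x,\kappa)}u(y,t_0)\,dy\le\frac Cs\int_{t-1}^{t+1}\int_\Sigma|\nabla u| .$$
We average in $t_0$ and apply the Cauchy-Schwarz inequality. As $|\Sigma|\le Cs$, this proves \eqref{point}.

Note that $\Sigma\subset B(x,2r)$. So, if $(x,t)\in Q_a$, the domain of integration in \eqref{point} lies in $Q_{a+2r}$. Fix $r\in(0,\delta)$, write $x=(x',g(x')+r)$, and integrate \eqref{point} over those $(x',t)$ for which $(x,t)\in Q_a$. A given point lies in the domain of integration only for a set of $(x',t)$ of measure at most $Cr^{n+1}$. By Fubini's theorem, and letting $s\to0$, we get
$$\iint\frac{M^2}{r^2}\,dx'dt\le CJ(a+2\delta).$$
Since $dx=dx'dr$, integration over $r\in(0,\delta)$ completes the proof.
\end{proof}

We also need a standard absorption lemma (see \cite[Chapter V, Lemma 3.1]{Gi}).

\begin{lemma}\label{lemIter}
Let $A,\gamma,R>0$ and let $Y\ge0$ be bounded on $[R,2R]$. If $Y(a)\le\frac12Y(b)+A(b-a)^{-\gamma}$ whenever $R\le a<b\le2R$, then $Y(R)\le C(\gamma)AR^{-\gamma}$.
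\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm1}(i)]
By the Liouville theorem of \cite{Q} and the doubling argument of \cite[Theorem~3.1]{PQS2}, every nonnegative solution of $u_t-\Delta u=u^p$ in $\Omega\times\R$ satisfies $u\le C(n,p)d^{-\alpha}$ when $p<p_S$. This interior estimate holds in any domain, without boundary conditions.

Thus $u_t-\Delta u=Vu$ with $0\le V\le Ch^{-2}$. Interior estimates for this linear equation, in the cylinder defining $M$, give $u+h|\nabla u|\le CM$. Since also $M\le Ch^{-\alpha}$, we obtain
\be{interior}
\E\le C\frac{M^2}{h^2}\le Ch^{-2-2\alpha}\quad\hbox{in }\Omega\times\R.
\ee

Let $R\le a<b\le2R$, $\rho=(b-a)/3$ and $\delta=\eps\rho$, where $0<\eps\le\frac12$. We split $Q_a$ according to whether $h<\delta$ or $h\ge\delta$. By \eqref{interior} and Lemma~\ref{lemFlux},
$$E(a)\le C\delta J(a+\rho)+CR^{n+2}\delta^{-2-2\alpha}.$$
By Lemma~\ref{lemRellich} with a standard cut-off function, and then \eqref{ut},
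$$J(a+\rho)\le\frac C\rho E(b)+2\Bigl(\iint_{Q_{a+2\rho}}u_t^2\Bigr)^{1/2}E(b)^{1/2}\le\frac C\rho E(b).$$
Fixing $\eps=\eps(n,p,L)$ small, we arrive at
$$E(a)\le\tfrac12E(b)+CR^{n+2}(b-a)^{-2-2\alpha}.$$
Since $E(2R)<\infty$, Lemma~\ref{lemIter} yields
\be{growth}
E(R)\le CR^{n-2\alpha},\quad R>0.
\ee

The condition $p<p_S$ means that $n-2-2\alpha<0$. By \eqref{ut} and \eqref{growth}, we have $\iint_{Q_R}u_t^2\le CR^{n-2-2\alpha}$, so $u$ does not depend on $t$. Then \eqref{growth} becomes $\int_{B_R}\E\le CR^{n-2-2\alpha}$. Letting $R\to\infty$, we conclude that $u\equiv0$.
\end{proof}

For $p=p_S$ there is no pointwise interior estimate like \eqref{interior}. We replace it by two known facts about positive solutions of $-\Delta u=u^{p_S}$, where now $\alpha=(n-2)/2$. The first is Schoen's energy estimate (see \cite{LZ} for a proof):
\be{schoen}
\int_{B(y,r)}u^{p+1}\le C_0(n)\quad\hbox{if $u$ is a solution in }B(y,3r).
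\ee
The second is the usual small energy estimate, which follows from Moser iteration because $u^{p-1}$ is small in $L^{n/2}$. There exists $\eps_0(n)>0$ such that, for any solution in $B(y,r)$,
\be{small}
\int_{B(y,r)}u^{p+1}\le\eps_0\quad\Longrightarrow\quad u\le Cr^{-\alpha}\ \hbox{ in }B(y,r/2).
\ee

\begin{lemma}\label{lemCut}
Let $n\ge3$, $p=p_S$, let $u$ be a positive solution of \eqref{LE} and let $a,\rho>0$. There is a Lipschitz function $\zeta:\Omega\to[0,1]$ such that $\zeta=1$ in $\Omega\cap B_a$, $\zeta=0$ outside $B_{a+\rho}$, $|\nabla\zeta|\le C/\rho$ and, at every point where $\nabla\zeta\ne0$,
\be{good}
\E\le C\min(h,\rho)^{-n},\qquad\hbox{and}\qquad\E\le C\frac{M^2}{h^2}\ \hbox{ if }h\le\rho.
\ee
\end{lemma}

\begin{proof}
The function $r(x)=\min(h(x),\rho)/(64L)$ is $\frac1{32}$-Lipschitz. By Vitali's covering lemma, there are points $x_j\in\Omega$ such that, with $r_j=r(x_j)$, the balls $B(x_j,r_j)$ cover $\Omega$ and the balls $B(x_j,r_j/5)$ are disjoint. In $B(x_j,6r_j)$ we have $r_j/2\le r\le2r_j$. Hence this ball lies in $\Omega$, and the balls $B(x_j,2r_j)$ form a locally finite cover of $\Omega$ with overlap at most $C(n)$.

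Fix an integer $k\ge C_0/\eps_0$, and divide the annulus $\{r_j<|x-x_j|<2r_j\}$ into $k$ concentric shells of width $r_j/k$. By \eqref{schoen}, the integral of $u^{p+1}$ over one of them is at most $\eps_0$. Let $A_j$ be the middle third of this shell, and let $y\in A_j$. By \eqref{small} we have $u\le Cr_j^{-\alpha}$, that is $u^{p-1}\le Cr_j^{-2}$, in the ball $B(y,r_j/(6k))$. If $\bar u$ is the mean value of $u$ over this ball, linear interior estimates give
$$\E(y)\le Cr_j^{-2}\bar u^2\le Cr_j^{-n}.$$
If $h(y)\le\rho$, then $ch(y)\le r_j\le\kappa h(y)$, so that $\bar u\le CM(y)$. Thus \eqref{good} holds on each $A_j$.

Choose smooth functions $0\le\psi_j\le1$, equal to $1$ in $B(x_j,r_j)$ and supported in $B(x_j,2r_j)$, with $|\nabla\psi_j|\le Cr_j^{-1}\mathbf 1_{A_j}$. Let $\zeta_0:\R^n\to[0,1]$ be $(2/\rho)$-Lipschitz, equal to $1$ in $B_{a+\rho/4}$ and to $0$ outside $B_{a+3\rho/4}$. We set
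$$\chi_j=\frac{\psi_j}{\sum_i\psi_i},\qquad\zeta=\sum_j\zeta_0(x_j)\chi_j .$$
Then $\nabla\zeta=0$ outside $\bigcup_jA_j$. Since $2r_j<\rho/4$, $\zeta$ takes the required values in $B_a$ and outside $B_{a+\rho}$. Since $\sum_j\nabla\chi_j=0$, we have
$$|\nabla\zeta(x)|=\Bigl|\sum_j\bigl(\zeta_0(x_j)-\zeta_0(x)\bigr)\nabla\chi_j(x)\Bigr|\le\frac C\rho .$$
Finally, any $x,y\in\Omega$ are joined in $\Omega$ by a path of length at most $C|x-y|$, so $\zeta$ is Lipschitz.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}(ii)]
Suppose that $u\not\equiv0$, so that $u>0$ in $\Omega$. Let $R\le a<b\le2R$, $\rho=(b-a)/2$ and $\delta=\eps\rho$, where $0<\eps\le\frac12$. We apply Lemma~\ref{lemRellich} with $I=(-a^2,a^2)$ and the function $\zeta$ of Lemma~\ref{lemCut}. Using $u_t=0$, \eqref{good} and Lemma~\ref{lemFlux}, we get
$$J(a)\le\frac C\rho\iint_{Q_{a+\rho}\cap(S_\delta\times\R)}\frac{M^2}{h^2}+\frac{CR^{n+2}}{\rho\,\delta^n}\le C\eps J(b)+C\eps^{-n}R^{n+2}(b-a)^{-n-1}.$$
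For $\eps$ small, Lemma~\ref{lemIter} gives $J(R)\le CR$ for all $R>0$. But $u$ is independent of $t$, so $J(R)/R^2$ is nondecreasing. Hence $J\equiv0$. By Lemma~\ref{lemFlux} we get $M\equiv0$, a contradiction.
\end{proof}

\section{Proofs of Theorem~\ref{thm2} and Proposition~\ref{prop1}}

With Theorem~\ref{thm1} at hand, the rescaling method of \cite{GS2,PQS2} applies.

\begin{proof}[Proof of Theorem~\ref{thm2}]
Suppose that \eqref{univ} fails along a sequence of solutions $u_k$, defined on $D\times(0,T_k)$. Let $N_k(t)=\|u_k(\cdot,t)\|_\infty^{p-1}$. The doubling lemma \cite[Lemma~5.1]{PQS1} provides times $t_k$ such that $\lambda_k:=N_k(t_k)^{-1/2}\to0$, the interval $\{|t-t_k|\le k\lambda_k^2\}$ lies in $(0,T_k)$, and $N_k\le2N_k(t_k)$ on this interval. Let $x_k$ be a maximum point of $u_k(\cdot,t_k)$. We may assume that $x_k\to\bar x\in\overline D$. Set
$$v_k(y,s)=\lambda_k^\alpha u_k(x_k+\lambda_ky,\,t_k+\lambda_k^2s),\qquad y\in D_k:=\lambda_k^{-1}(D-x_k),\quad|s|\le k,$$
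and $v_k=0$ for $y\notin D_k$. Then $v_k(0,0)=1$, $0\le v_k\le2^{1/(p-1)}$ and, in $D_k\times(-k,k)$,
$$\partial_sv_k-\sum a_{ij}\partial_{ij}v_k-\lambda_k\sum b_i\partial_iv_k=m\,v_k^p+o(1).$$
Here $a_{ij},b_i,m$ are evaluated at $x_k+\lambda_ky$, and the $o(1)$ is uniform. The sets $D_k$ satisfy a uniform exterior cone condition. By the interior and boundary H\"older estimates of Krylov and Safonov (see \cite[Chapter VII]{Lie}), a subsequence of $(v_k)$ converges locally uniformly in $\R^{n+1}$ to a function $v$ with $v(0,0)=1$.

If ${\rm dist}(0,\partial D_k)\to\infty$, put $D_\infty=\R^n$. Otherwise, along a subsequence and in fixed orthonormal coordinates, $D_k$ coincides in a ball of radius $c/\lambda_k$ with the epigraph of a function $g_k$. These functions have a common Lipschitz constant, and $g_k(0)$ is bounded. We may thus assume that they converge locally uniformly, and we let $D_\infty$ be the epigraph of the limit. In both cases, $v=0$ outside $D_\infty\times\R$ and, by interior $L^q$ and Schauder estimates, $v$ is a classical solution of
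$$\partial_sv-\sum a_{ij}(\bar x)\partial_{ij}v=m(\bar x)v^p\quad\hbox{in }D_\infty\times\R.$$

Up to rotation, Lipschitz epigraphs are exactly the open sets $G\ne\emptyset,\R^n$ such that $G+\mathcal C\subset G$ for some nonempty open convex cone $\mathcal C$. This class is invariant under linear isomorphisms. After a linear change of variables and multiplication of $v$ by a constant, we therefore contradict either \cite{Q} or Theorem~\ref{thm1}(i). The elliptic assertion follows from \eqref{univ} with $T=2$ and $t=1$.
\end{proof}

For Proposition~\ref{prop1}, we show that a cavity with a thin neck carries a solution of its own. We use the penalization method of \cite{dPF}, with a Hardy potential as in \cite{MVS}.

\begin{lemma}\label{lemCavity}
Let $n\ge3$ and $n/(n-2)<p<p_S$. There exist $\eps,c>0$ with the following property. If $D$ is a bounded domain, regular for the Dirichlet problem, such that
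\be{cavity}
B(z,r)\subset D\quad\hbox{and}\quad\bigl|D\cap\{2r<|x-z|<4r\}\bigr|\le\eps r^n,
\ee
then $-\Delta u=u^p$ has a positive solution in $D$ with $u=0$ on $\partial D$ and $\|u\|_\infty\ge cr^{-\alpha}$.
\end{lemma}

\begin{proof}
We may assume $z=0$ and $r=1$. All constants below depend only on $n,p$. Note that $0<\alpha<n-2$. For a small fixed $\eta\in(0,\alpha(n-2-\alpha))$, let
$$f(x,s)=s_+^p\ \hbox{ if }|x|<3,\qquad f(x,s)=s_+\min\bigl(s_+^{p-1},\eta|x|^{-2}\bigr)\ \hbox{ if }|x|\ge3.$$
Let $\mathcal I$ be the energy functional of $-\Delta u=f(x,u)$ on $H^1_0(D)$. By Hardy's inequality, $\mathcal I$ has the mountain pass geometry and
$$\mathcal I(u)-\frac{\mathcal I'(u)u}{p+1}\ge\Bigl(\frac12-\frac1{p+1}\Bigr)\int|\nabla u|^2-\frac\eta2\int\frac{u^2}{|x|^2}\ge c\int|\nabla u|^2 .$$
Hence the Palais-Smale condition holds. The mountain pass level is at most $C$, as one sees by using a function supported in $B_1$. We obtain a critical point $u>0$ with $\|\nabla u\|_2\le C$. Multiplying its equation by $u$ and using Hardy's inequality again, we find $\|u\|_\infty\ge c$.

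Extended by $0$, the function $u$ satisfies $-\Delta u\le u^{p-1}u$ weakly in $\R^n$. By Sobolev's inequality and $p<p_S$, we have $\|u^{p-1}\|_q\le C$ for some $q>n/2$. The local maximum principle, H\"older's inequality and \eqref{cavity} then give
$$\sup_{B(y,1/2)}u\le C\|u\|_{L^2(B(y,1))}\le C\eps^{1/n},\qquad|y|=3.$$
In $D\setminus\overline B_3$, the function $u$ is a subsolution and $|x|^{-\alpha}$ is a supersolution of the coercive operator $-\Delta-\eta|x|^{-2}$. Hence $u\le C\eps^{1/n}|x|^{-\alpha}$ there. For $\eps$ small this implies $u^{p-1}\le\eta|x|^{-2}$, so that $f(x,u)=u^p$ throughout $D$. Being bounded, $u$ is a classical solution.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop1}]
There is a smooth diffeomorphism $\Phi_0$ of $\R^n$, equal to the identity outside a compact subset of $B_1$, which turns $\R^n_+$ into a half-space with a ball attached by a thin tube. We can arrange that $\Phi_0(\R^n_+)$ satisfies \eqref{cavity} for some ball $B(z,4r)\subset B_1$. Take a sequence of disjoint balls centered on the face $\{x_n=0\}$ of the cube, not meeting the other faces, and shrinking to a point. Let $\Phi$ be the rescaled copy of $\Phi_0$ in each of these balls, and the identity elsewhere. Then $\Phi$ is bi-Lipschitz, so $D$ is regular for the Dirichlet problem. Since $D$ satisfies \eqref{cavity} with arbitrarily small $r$, Lemma~\ref{lemCavity} gives the result.
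\end{proof}

\section{Proof of Theorem~\ref{thm3}}

We keep the notation $h,S_s,\kappa$ of Section~2, and constants may now also depend on $q$. We need a bilinear version of Lemmas~\ref{lemRellich} and~\ref{lemFlux}.

For an open set $O\subset\R^n$, let $\mathcal P(O)$ be the set of nonnegative $w\in C(O)$ which vanish in $O\setminus\Omega$ and are such that $f_w$, defined as $-\Delta w$ in $O\cap\Omega$ and as $0$ elsewhere, belongs to $L^\infty_{loc}(O)$. As in Lemma~\ref{lemEnergy}, we have $\mathcal P(O)\subset H^1_{loc}(O)$. For $u,v\in\mathcal P(O)$ and $\zeta\in C_c^\infty(O)$, put
$$\langle\mu_{u,v},\zeta\rangle=\int\Bigl(\zeta\,(f_u\partial_nv+f_v\partial_nu)+\partial_n\zeta\,\nabla u\cdot\nabla v-(\partial_nv\,\nabla u+\partial_nu\,\nabla v)\cdot\nabla\zeta\Bigr).$$
Let $M_w(x)$ denote the mean value of $w$ over $B(x,\kappa h(x))$.

\begin{lemma}\label{lemBil}
The distribution $\mu_{u,v}$ is a nonnegative measure. If moreover $u,v\in\mathcal P(\R^n)$ are superharmonic in $\Omega$, then
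\be{bil}
M_u(x)M_v(x)\,h(x)^{n-3}\le C\mu_{u,v}\bigl(B(x,3h(x))\bigr),\quad x\in\Omega.
\ee
\end{lemma}

\begin{proof}
Kato's inequality, applied to $(u-\eps)_+$ with $\eps\to0$, shows that $\sigma_u:=\Delta u+f_u$ is a nonnegative measure in $O$, carried by $\partial\Omega$. The same holds for $\sigma_v$. We integrate $\zeta(v(\cdot+se_n)-v)/s$ against $\sigma_u$. We also integrate $\zeta(u-u(\cdot-se_n))/s$, which vanishes on $\partial\Omega$, against $\sigma_v$. Both are continuous $H^1$ functions with compact support. Adding the two identities and letting $s\to0^+$ as in Lemma~\ref{lemRellich}, we find
$$\langle\mu_{u,v},\zeta\rangle=\lim_{s\to0^+}\frac1s\int\zeta\,v(\cdot+se_n)\,d\sigma_u .$$
This proves the first assertion.

For \eqref{bil} we may assume $h(x)=1$. Let $B=B(x,\kappa)$ and $O=B(x,3)$. Since $B(x,3\kappa)\subset\Omega$, the mean value inequality gives
\be{weakH}
u\ge2^{-n}M_u(x)\quad\hbox{and}\quad v\ge2^{-n}M_v(x)\quad\hbox{in }B.
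\ee
Let $\varphi\in\mathcal P(O)$ solve $-\Delta\varphi=\mathbf 1_B$ in $O\cap\Omega$ with zero boundary values. Then $\varphi\le C$ and $M_\varphi(x)\ge c$. By \eqref{weakH} and the maximum principle, we have $u\ge a\varphi$ and $v\ge b\varphi$ in $O$, where $a=cM_u(x)$ and $b=cM_v(x)$. By bilinearity,
$$\mu_{u,v}-ab\,\mu_{\varphi,\varphi}=\mu_{u-a\varphi,\,v}+\mu_{a\varphi,\,v-b\varphi}\ge0\quad\hbox{in }O.$$
Take $\zeta\in C_c^\infty(O)$ with $0\le\zeta\le1$ and $\zeta=1$ in $B(x,2)$. The proofs of \eqref{rell} and \eqref{point} involve only test functions supported in $O$, so they apply to $\varphi$, with $G=\mathbf 1_B$. They give
$$\langle\mu_{\varphi,\varphi},\zeta\rangle\ge\limsup_{s\to0^+}\frac1s\int_{S_s}\zeta|\nabla\varphi|^2\ge cM_\varphi(x)^2\ge c,$$
and \eqref{bil} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
Let $(u,v)$ solve \eqref{sys} in $\Omega$ and vanish on $\partial\Omega$. Set
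$$\alpha_1=\frac{2(p+1)}{pq-1},\quad\alpha_2=\frac{2(q+1)}{pq-1},\quad\gamma=\alpha_1+\alpha_2+2,\quad\E=|\nabla u||\nabla v|+u^{q+1}+v^{p+1}.$$
The condition on $p,q$ means that $\gamma>n$. By \cite[Theorem~4.3]{PQS1}, the Liouville property in $\R^n$ implies $u\le Ch^{-\alpha_1}$ and $v\le Ch^{-\alpha_2}$. We claim that
\be{intsys}
\E\le CM_uM_vh^{-2}\le Ch^{-\gamma}.
\ee
The second inequality is clear. For the first, by scaling and symmetry it suffices to consider a point $x$ where $h(x)=1$ and $M_u\le M_v$. In $B(x,\kappa)$ we have $u,v\le C$, hence $0\le-\Delta(u+v)\le C(u+v)$. Therefore $u+v\le CM_v$ in $B(x,\kappa/2)$. By \eqref{weakH} we have $-\Delta u\ge cM_v^p$ in $B(x,\kappa)$, so that $M_v^p\le CM_u$. It follows that $|\Delta u|\le CM_u$ and $|\Delta v|\le CM_v$ in $B(x,\kappa/2)$. Thus $u+|\nabla u|\le CM_u$ and $v+|\nabla v|\le CM_v$ at $x$. Since $M_v^{p+1}\le CM_uM_v$ and $M_u^{q+1}\le CM_u^2\le CM_uM_v$, the claim follows.

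Let $E(R)=\int_{B_R}\E$, $R\le a<b\le2R$, $\rho=(b-a)/2$ and $\delta=\eps\rho$ with $0<\eps\le\frac13$. By \eqref{intsys}, \eqref{bil} and Fubini's theorem,
$$E(a)\le C\delta\,\mu_{u,v}(B_{a+\rho})+CR^n\delta^{-\gamma}.$$
Since $f_u\partial_nv+f_v\partial_nu=\partial_n\bigl(\frac{v^{p+1}}{p+1}+\frac{u^{q+1}}{q+1}\bigr)$, the definition of $\mu_{u,v}$ gives $\mu_{u,v}(B_{a+\rho})\le C\rho^{-1}E(b)$. For $\eps$ small, Lemma~\ref{lemIter} yields $E(R)\le CR^{n-\gamma}$. Hence $u\equiv v\equiv0$.

The bound in a bounded Lipschitz domain follows as in the proof of Theorem~\ref{thm2}. One rescales at a maximum point of $u_k^{1/\alpha_1}+v_k^{1/\alpha_2}$, with $1/\lambda_k$ equal to this maximum.
\end{proof}

\section{Proof of Theorem~\ref{thm4}}

Solutions are again extended by $0$. We recall the estimate of Lions \cite{Lio}: any solution of $-\Delta u=|\nabla u|^p$ in an open set $\Omega\ne\R^n$ satisfies
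\be{lions}
|\nabla u|\le C(n,p)\,d^{-\beta}.
\ee
For $p\le2$ we also need a boundary estimate.

\begin{lemma}\label{lemBarrier}
Let $1<p\le2$, let $\Omega$ be an $L$-Lipschitz epigraph and $z\in\partial\Omega$. Let $u$ solve $-\Delta u=|\nabla u|^p$ in an open set $G\subset\Omega$, with $|u|\le A$ in $G\cap B(z,r)$ and $u=0$ on $\partial G\cap B(z,r)$. Then
$$|u(x)|\le C(n,L,A,r)\,|x-z|^\nu\quad\hbox{in }G\cap B(z,r),\qquad\hbox{where }\nu=\nu(n,L)>0.$$
\end{lemma}

\begin{proof}
Since $|\nabla u|^p\le1+|\nabla u|^2$, both $w=e^u-1$ and $w=-u$ satisfy $-\Delta w\le e^A$. Let $\Psi$ be a positive homogeneous harmonic function in the cone $\{y_n>-2L|y'|\}$ which vanishes on its boundary. Its degree $\nu$ lies in $(0,1)$, and $\Psi(x-z)$ is comparable to $|x-z|^\nu$ on $\overline\Omega$. By the maximum principle, $w\le C\Psi(x-z)-\frac{e^A}{2n}|x-z|^2$ for $C$ large.
\end{proof}

Lemma~\ref{lemBarrier}, \eqref{lions} and Schauder estimates imply the following compactness property.

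\smallskip
\noindent(C) \emph{Let $1<p\le 2$ and let $v_k$ solve \eqref{HJ} in $L$-Lipschitz epigraphs $\Omega_k\ni0$. Assume that ${\rm dist}(0,\partial\Omega_k)$ and $\sup_{B_k}|v_k|$ are bounded. Then, along a subsequence, the $\Omega_k$ converge to a Lipschitz epigraph $\Omega_\infty$, and the $v_k$ converge locally uniformly in $\R^n$ to a solution of \eqref{HJ} in $\Omega_\infty$, extended by $0$.}
\smallskip

We shall also use that a bounded, nonnegative subharmonic function $w$ on $\R^n$ which vanishes outside a Lipschitz epigraph is zero. Indeed, averaging over large balls gives $\sup w\le(1-c)\sup w$.

\begin{proof}[Proof of Theorem~\ref{thm4}(i)]
Let $u$ be a solution. Since $\beta>1$, it follows from \eqref{lions} that $u$ has a limit $\ell$ as $x_n\to\infty$, which is independent of $x'$, and that
\be{lim}
|u-\ell|\le Ch^{1-\beta}.
\ee

We first show that $u$ is bounded, by the argument of \cite[Lemma~5]{PS}. Suppose not, and let $N=|u|^{1/(\beta-1)}$. The variant of the doubling lemma in \cite[Lemma~4]{PS} gives points $x^k$ such that $\lambda_k:=1/N(x^k)\to0$ and $N\le2^{1/k}N(x^k)$ in $B(x^k,k\lambda_k)$. By \eqref{lim}, we have $h(x^k)\le C\lambda_k$ for large $k$. So (C) applies to $v_k(y)=\lambda_k^{\beta-1}u(x^k+\lambda_ky)$. The limit satisfies $|v|\le1=|v(0)|$ and vanishes outside $\Omega_\infty$. This contradicts the strong maximum principle. Thus $u$ is bounded. Since its negative part $u_-$ is subharmonic, we get $u\ge0$ and $\ell\ge0$.

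Next let $u,\tilde u$ be solutions with limits $\ell\le\tilde\ell$. We claim that $u\le\tilde u$. Otherwise $\sigma:=\sup(u-\tilde u)\in(0,\infty)$, and by \eqref{lim} the function $h$ is bounded along a maximizing sequence. As in \cite{FPS,PS}, we translate along this sequence. By (C) we obtain two solutions $v,\tilde v$ in a Lipschitz epigraph $\Omega_\infty$ such that $v-\tilde v\le\sigma$, with equality at $0$. The difference solves a linear equation with locally bounded drift and no zero order term, and it vanishes outside $\Omega_\infty$. The strong maximum principle gives a contradiction, which proves the claim. Uniqueness follows, and so does the strict ordering, again by the strong maximum principle.

It remains to construct $u_\ell$ for $\ell>0$. In the cone $\mathcal C=\{y_n>L|y'|\}$, let
$$\varrho(y)=y_n-L^2|y'|^2/y_n,\qquad\underline u=\ell-A\varrho^{1-\beta}.$$
We have $1\le|\nabla\varrho|\le C$, $|\Delta\varrho|\le C/\varrho$ and $p\beta=\beta+1$. Hence $-\Delta\underline u<|\nabla\underline u|^p$ in $\mathcal C$ for $A$ large, and $\underline u\to-\infty$ on $\partial\mathcal C$. For $z\in\partial\Omega$ and $x\in z+\mathcal C$, we have $x\in\Omega$ and $\varrho(x-z)\le2h(x)$. So there is $h_0>0$, independent of $z$, such that $\underline u(x-z)\le0$ whenever $h(x)\le h_0$.

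Let $\psi:\R^n\to[0,\ell]$ be smooth, with $\psi=0$ for $h\le h_0/2$ and $\psi=\ell$ for $h\ge h_0$. Exhaust $\Omega$ by smooth bounded domains $G_k$. Since $p\le2$ and constants are solutions, the equation has a solution $u^k$ in $G_k$ with $u^k=\psi$ on $\partial G_k$ and $0\le u^k\le\ell$ (see \cite{AC}). By comparison, $u^k\ge\underline u(\cdot-z)$ in $G_k\cap(z+\mathcal C)$. Taking $z=(x',g(x'))$, we get $u^k\ge\ell-Ah^{1-\beta}$. By \eqref{lions} and Lemma~\ref{lemBarrier} with $r=h_0/(4L)$, a subsequence converges to a solution $u_\ell$ of \eqref{HJ} such that $\ell-Ah^{1-\beta}\le u_\ell\le\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm4}(ii)]
A function $u$ solves \eqref{HJ} if and only if $w=e^u-1$ is harmonic in $\Omega$ and vanishes on $\partial\Omega$. Then $w_-$ is bounded and subharmonic, so $w\ge0$. By the boundary Harnack principle, the nonnegative harmonic functions vanishing on $\partial\Omega$ are exactly the nonnegative multiples of a single positive one (see \cite[Lemma~3.7]{KT}).
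\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm4}(iii)]
Now $\beta<1$. Integrating \eqref{lions} along the segment to a nearest boundary point, we get $|u|\le Cd^{1-\beta}$. Let $\omega=U_0^{-1}(u_+)$. In $\{u>0\}$ we have
\be{omega}
\omega\Delta\omega=\beta\bigl(|\nabla\omega|^2-|\nabla\omega|^p\bigr),\qquad|\nabla\omega|=c(p)\,u^{\beta/(1-\beta)}|\nabla u|\le C .
\ee
We claim that $|\nabla\omega|\le1$. Otherwise, let $W>1$ be the supremum of $|\nabla\omega|$, approached at points $x^k$, and let $d_k=d(x^k)$. A subsequence of $d_k^{\beta-1}u(x^k+d_ky)$ converges in $C^2_{loc}(B_1)$ to a solution, and this scaling leaves $|\nabla\omega|$ unchanged. For the limit, $|\nabla\omega|$ attains its maximum $W$ at $0$. In particular the limit is positive and has nonzero gradient at $0$, so it is smooth nearby. At this point, Bochner's formula and \eqref{omega} give
$$0\ge\tfrac12\Delta|\nabla\omega|^2\ge\nabla\omega\cdot\nabla\Delta\omega=\beta\omega^{-2}W^2(W^p-W^2)>0,$$
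which is absurd.

It follows that $\omega\le d$, that is, $u\le U_0(d)$. Moreover, by \eqref{omega}, $\omega$ is subharmonic in $\R^n$, and so is $u_-$. These two functions are continuous and nonnegative, and their product is zero. Place the origin on $\partial\Omega$. By the monotonicity formula of Alt, Caffarelli and Friedman \cite{ACF}, the function
$$\Theta(R)=R^{-4}\int_{B_R}\frac{|\nabla\omega|^2}{|x|^{n-2}}\int_{B_R}\frac{|\nabla u_-|^2}{|x|^{n-2}}$$
is nondecreasing, and it satisfies
$$\Theta(R)\le CR^{-4}\sup_{B_{2R}}\omega^2\,\sup_{B_{2R}}u_-^2\le CR^{-2\beta}.$$
Hence $\Theta\equiv0$, so that $\omega\equiv0$ or $u_-\equiv0$.

Finally, a convex open set other than $\R^n$ or a half-space lies in a slab or in a wedge of opening $\vartheta<\pi$. In the first case $\omega$ and $u_-$ are bounded. In the second they are $O(|x|)=o(|x|^{\pi/\vartheta})$ at infinity. In both cases they vanish, by the Phragm\'en-Lindel\"of principle.
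\end{proof}

\end{document}
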